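\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{theoremintro}{Theorem}

\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Brp}{{}_p\mathrm{Br}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\Hf}{H^{\flat}}
\newcommand{\Xan}{X^{\mathrm{an}}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Cyclicity in degree $p$ over $p$-adic curves]
{Cyclicity of division algebras of degree $p$ over function fields of $p$-adic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Saltman proved that a division algebra of prime degree $\ell$ over the function field of a $p$-adic curve is cyclic, provided that $\ell\neq p$. We settle the remaining case $\ell=p$. More generally, we show that division algebras of degree $p$ are cyclic over every function field in one variable over a complete discretely valued field of characteristic $0$ whose residue field is perfect of characteristic $p$. No roots of unity are required. The proof combines a normal form for wild Brauer classes over the completions of the function field, a chain lemma for symbols, and patching on the Berkovich curve.
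\end{abstract}

\maketitle

A central division algebra of degree $n$ over a field $F$ is {\it cyclic} if it contains a cyclic Galois extension of $F$ of degree $n$. Algebras of degree $2$ are cyclic, and so are algebras of degree $3$, by a theorem of Wedderburn. A classical problem, going back to Albert, asks for the same conclusion in every prime degree (cf. [ABGV], \S 1). Suppose that $F$ is the function field of a curve over a $p$-adic field. Saltman ([S2], 5.1) solved the problem over $F$ for all primes $\ell\neq p$. Later work on the cyclic structure of algebras over $F$, such as Brussel's second proof ([Br]) and the bound on cyclic length in ([BMT]), also excludes the residue characteristic. For $\ell=p\geq 5$ the question has, as far as we know, remained open even for $F=\QQ_p(t)$. We answer it and obtain the following

\begin{theoremintro}
Over the function field of a curve over a $p$-adic field, every central division algebra of prime degree is cyclic.
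\end{theoremintro}

Finiteness of the residue field plays no role in degree $p$. What we prove is the following

\begin{theoremintro}
Let $F$ be a function field in one variable over a complete discretely valued field $K$ of characteristic $0$. Assume that the residue field $\kappa$ of $K$ is perfect of characteristic $p>0$. Then every central division algebra of degree $p$ over $F$ is cyclic.
\end{theoremintro}

If $\kappa$ is algebraically closed and $p$ is odd, we show moreover that every Brauer class of period $p$ over $F$ is the class of one cyclic algebra of degree $p$ (\ref{algclosed}).

Our starting point is the method by which Parimala and Suresh ([PS]) bounded the index of an algebra of period $p$ over $F$ by $p^2$. Over a complete discretely valued field, they use Kato's filtration ([K1]) to write a class as a sum of symbols, with one slot running through a parameter and lifts of a $p$-basis of the residue field ([PS], 2.2). They then pass to $F$ by the patching theorems of Harbater, Hartmann and Krashen ([HHK]). In our situation such a basis has two elements, so this method produces two symbols. We let the basis move. If $(g,f)$ is the leading term of a class, we expand the remainder in the basis $f$, $(1-g)/g$. The Steinberg relation then absorbs both of the resulting symbols into $(g,f)$.

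We need this at all real valuations of $F$, discrete or not. Call a Brauer class over a complete valued field {\it tame} if an unramified extension splits it.

\begin{theoremintro}
Let $K$ and $F$ be as in Theorem 2, with $p$ odd, and let $\alpha\in\Br(F)$ have period $p$. Let $M$ be the completion of $F$ at a real valuation which extends that of $K$. Then $\alpha_M$ is tame or is the class of a cyclic algebra of degree $p$.
\end{theoremintro}

The local cyclic presentations are far from unique, and they have to be made compatible before they can be patched. The tool for this is the following chain lemma.

\begin{theoremintro}
In Theorem 3, suppose that the value group of $M$ has rational rank $2$. Let $\chi,\chi'\in H^1(M,\ZZ/p)$ and $f,f'\in M^*$ satisfy $(\chi,f)=(\chi',f')$ in $\Br(M)$. Then one can pass from the first pair to the second in finitely many steps, each of which changes only one entry and preserves the Brauer class.
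\end{theoremintro}

Each step of such a chain is given by a norm, and so it can be approximated over $F$. We cut the Berkovich curve of $F$ at finitely many valuations of rational rank $2$, as in Mehmeti's form of patching ([Me]), and match the local presentations there. Their second slots then glue to an element $f\in F^*$ such that $F(\sqrt[p]{f})$ splits the algebra.

Some other ingredients have antecedents. Wild division algebras over complete discretely valued fields were studied by Saltman ([S1]) and Kato ([K1]), and recently by Zhao ([Z]); we claim no novelty for the discrete case of Theorem 3. The blowing up argument in \S 4 is modelled on Kato's removal of the non-clean points of a character on a surface ([K2]). For $p=3$, a chain lemma over arbitrary fields containing the cube roots of unity is due to Rost ([R]).

\section{Symbols and $p$-bases}

Until (\ref{degreep}), $p$ is an odd prime and $\zeta$ is a primitive $p^{\rm th}$ root of unity. Let $M$ be a field of characteristic $0$, $E=M(\zeta)$ and $\Delta=\mathrm{Gal}(E/M)$. For $\sigma\in\Delta$ choose an integer $\omega(\sigma)$ with $\sigma(\zeta)=\zeta^{\omega(\sigma)}$. For $x,y\in E^*$, we write $(x,y)\in\Brp(E)$ for the symbol defined by $\zeta$. It is bimultiplicative, $(x,1-x)=0$, and $(x,x)=0$ because $p$ is odd. We have $\sigma(x,y)=\omega(\sigma)^{-1}(\sigma x,\sigma y)$.

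Call $g\in E^*$ {\it admissible} if $\sigma(g)\in g^{\omega(\sigma)}E^{*p}$ for all $\sigma\in\Delta$. Kummer theory identifies $H^1(M,\ZZ/p)$ with the group of admissible classes in $E^*/E^{*p}$. If $\chi$ corresponds to $g$ and $f\in M^*$, then the cyclic class $(\chi,f)$ restricts to $(g,f)$. The restriction $\Brp(M)\to\Brp(E)$ is injective.

A {\it presentation} of $\alpha\in\Brp(M)$ is a pair $\pair{g}{f}$ with $g$ admissible, $f\in M^*$ and $\alpha_E=(g,f)$. We call $\alpha$ {\it cyclic} if it has a presentation. A division algebra of degree $p$ is cyclic if and only if its class is. Two presentations of $\alpha$ are {\it linked} if their first entries, or their second entries, agree up to a $p^{\rm th}$ power. They are {\it equivalent} if a finite chain of linked presentations joins them.

Choose integers $n$ and $n_\sigma$ with $n|\Delta|\equiv 1$ and $n_\sigma\omega(\sigma)\equiv n$ modulo $p$, all equal to $1$ if $\Delta$ is trivial. For $x\in E^*$ and $\beta\in\Brp(E)$, put
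$$
P_0(x)=\Nm_{E/M}(x)^n,\qquad P_1(x)=\prod_\sigma\sigma(x)^{n_\sigma},\qquad
\varepsilon(\beta)=n\sum_\sigma\sigma(\beta).
$$
Then $P_0(x)\in M^*$, the element $P_1(x)$ is admissible, and $\varepsilon$ fixes the classes which come from $M$. The second part of the next lemma is Albert's criterion.

\begin{lemma}\label{proj}
Let $x\in E^*$, $f\in M^*$, and let $g$ be admissible.

{\rm (i)} We have $\varepsilon(x,f)=(P_1(x),f)$ and $\varepsilon(g,x)=(g,P_0(x))$.

{\rm (ii)} If $M(\sqrt[p]{f})$ splits $\alpha\in\Brp(M)$, then $\alpha$ is cyclic.
\end{lemma}

\begin{proof}
Part (i) follows from the formula for $\sigma(x,y)$. In (ii) we have $\alpha_E=(x,f)$ for some $x\in E^*$, and hence $\alpha_E=\varepsilon(\alpha_E)=(P_1(x),f)$.
\end{proof}

The following identity is standard (cf. [BK], \S 4).

\begin{lemma}\label{identity}
If $a,b\in E$ and $a(1-a)(1-b)(1-ab)\neq 0$, then
$$(1-a,1-b)=\Bigl(1-ab,\ \frac{a(1-b)}{1-a}\Bigr).$$
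\end{lemma}

\begin{proof}
The elements $(1-a)/(1-ab)$ and $a(1-b)/(1-ab)$ have sum $1$. Expand their symbol.
\end{proof}

All valuations in this paper are real valued. Let $v$ be a $\Delta$-invariant valuation on $E$ with $v(p)>0$. We write $x\sim y$ if $v(x/y-1)>0$, and we put
$$\lambda=\zeta-1,\qquad N=v(\lambda^p)=pv(p)/(p-1).$$
The following elementary facts will be used without comment.

\begin{itemize}
\item Let $v(c)>0$ and $(1-c)^p=1-y$. If $v(c^p)<N$, then $y\sim c^p$. Otherwise $v(y)\geq N$.
\item Suppose that $E$ is complete. If $v(y)>N$, then $1+y\in E^{*p}$. If $v(y)\geq N$, then $E(\sqrt[p]{1+y})/E$ is unramified.
\item Let $v(y)>0$ and $P_i(1-y)=1-y_i$. Then $v(y_i)\geq v(y)$. If $\sigma(y)\sim y$ for all $\sigma$, then $y_0\sim y$. If $\sigma(y)\sim\omega(\sigma)y$ for all $\sigma$, then $y_1\sim y$.
\end{itemize}

A {\it chart} in $E$ is a pair $(R,G)$, where $R\subset E$ is a noetherian local ring, $G$ is a subgroup of $E^*$ containing $R^*$, and the maximal ideal $\nn$ of $R$ is generated by elements of $G$. For subsets $S,T\subset E^*$, let $(S,T)$ be the group generated by the symbols $(x,y)$ with $x\in S$ and $y\in T$. For an ideal $I\subset\nn$, put
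$$H(I)=(1+I,G)\subset\Brp(E).$$

\begin{lemma}\label{comm}
Let $I\subset\nn$ be an ideal and $z\in G\cap\nn$. Then
$$(1+I,1+zR)\subset(1+zI,zR^*)\quad\text{and}\quad(1+I,1+\nn)\subset H(I\nn).$$
\end{lemma}

\begin{proof}
The group $1+zR$ is generated by the elements $1-zu$ with $u\in R^*$. Indeed, for $x\in\nn$ we have $1-zx=(1-z)(1-zu)$ with $u=(x-1)/(1-z)$. The first inclusion now follows from (\ref{identity}) with $a=zu$. If $z_1,\dots,z_r\in G$ generate $\nn$, then $1+\nn$ is the product of the groups $1+z_iR$. This gives the second inclusion.
\end{proof}

We say that $z_1,z_2\in G$ form a {\it basis} of the chart if, for every ideal $I\subset\nn$,
$$H(I)=(1+I,z_1)+(1+I,z_2)+H(I\nn).$$
Note that every element of $(1+I,z_i)$ is a single symbol. By (\ref{comm}), a basis remains a basis when its members are multiplied by elements of $G^p(1+\nn)$.

\begin{lemma}\label{basis}
Suppose that $R/\nn$ has characteristic $p$. Then $z_1,z_2\in G$ form a basis in each of the following cases.

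{\rm (i)} The field $R/\nn$ is perfect, and $G$ is generated by $z_1$, $z_2$, $R^*$ and $G^p$.

{\rm (ii)} The ring $R$ is a complete discrete valuation ring with field of fractions $E$, $G=E^*$, the field $R/\nn$ has $p$-rank $1$, $z_1$ is a unit whose residue is not a $p^{\rm th}$ power, and the order of $z_2$ is prime to $p$.

In case {\rm (ii)} we also have $(1+I,R^*)\subset(1+I,z_1)+H(I\nn)$ and $(R^*,R^*)\subset H(\nn)$.
\end{lemma}

\begin{proof}
In case (i), $R^*=R^{*p}(1+\nn)$ and (\ref{comm}) applies.

Case (ii) is the inductive step of ([PS], 2.2). Let $k=R/\nn$ and let $\pi$ be a parameter. By ([K1], Thm. 2; cf. [PS], \S 2), for $i\geq1$ the rule $\bar x\,d\bar y/\bar y\mapsto(1+x\pi^i,y)$ defines a homomorphism $\Omega^1_k\to H(\nn^i)/H(\nn^{i+1})$. Since $d\bar z_1/\bar z_1$ spans $\Omega^1_k$, we get the assertion on $(1+I,R^*)$. As $E^*$ is generated by $R^*$, $z_2$ and $E^{*p}$, it follows that $z_1,z_2$ form a basis. By the same theorem, the symbol of two units modulo $H(\nn)$ depends only on the symbol of their residues in $K_2(k)/p$. This group embeds in $\Omega_k^2=0$ (cf. [PS], \S 1).
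\end{proof}

To a pair $\pair{g}{f}$ of elements of $E^*$ with $g\neq1$ we always attach
$$m=1-g,\qquad \mu=m/g.$$
Then $(g,\mu)=0$, and (\ref{identity}) reads
\begin{equation}\tag{$*$}
(g,1-a)=(1-ma,\ \mu(1-a)).
\end{equation}
The pair is {\it regular} on $(R,G)$ if $g\in R$, the elements $g,m,f$ lie in $G$, and $f,\mu$ form a basis.

\begin{prop}\label{absorb}
Suppose that $E$ is complete for a valuation $v$ with $v(p)>0$, and let $(R,G)$ be a chart dominated by $v$. Let $\pair{g}{f}$ be a regular pair and $\beta\in(g,f)+H(m\nn)$. Then $\beta=(g',f')$ with
$$g'\in g(1+m\nn),\qquad 1-g'\in m(1+\nn),\qquad f'\in f(1+\nn).$$
Suppose further that $\Delta$ preserves $R$, $G$ and $mR$, that $g$ is admissible, that $f\in M$, and that $\beta=\alpha_E$ with $\alpha\in\Brp(M)$. Then $\alpha$ is cyclic.
\end{prop}

\begin{proof}
Suppose that $\beta-(g,f)\in H(m\nn^r)$ for some $r\geq1$. Since $f,\mu$ form a basis, there are $a,b\in\nn^r$ such that, modulo $H(m\nn^{r+1})$,
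$$\beta-(g,f)\equiv(1-mb,f)+(1-ma,\mu)\equiv(1-mb,f)+(g,1-a).$$
The second congruence follows from $(*)$ and (\ref{comm}). Put $g'=g(1-mb)$ and $f'=f(1-a)$. By (\ref{comm}), $(1-mb,1-a)\in H(m\nn^{r+1})$. Hence $\beta-(g',f')\in H(m\nn^{r+1})$. Since $1-g'=m(1+gb)$, the new pair is regular and the ideal $mR$ has not changed. We repeat this step. For large $r$, all elements of $\nn^r$ have value greater than $N$, so that $H(m\nn^r)=0$. This proves the first assertion.

Under the further hypotheses, $\varepsilon$ fixes $\beta-(g,f)$ and preserves $H(m\nn^{r+1})$. By (\ref{proj}), at each step we may replace $1-mb$ by $P_1(1-mb)\in1+m\nn^r$ and $1-a$ by $P_0(1-a)\in1+\nn^r$. The final pair is then a presentation of $\alpha$.
\end{proof}

\section{Tame classes and discrete valuations}

In this section $M$ is a complete valued field of characteristic $0$. Suppose that its residue characteristic is $p$, and let $\alpha\in\Brp(M)$. If $\alpha_E$ is a sum of symbols $(1+y,z)$ with $v(y)\geq N$, then $\alpha$ is tame. Indeed, $\alpha$ is then split by $M^{\rm ur}(\zeta)$, whose degree over the maximal unramified extension $M^{\rm ur}$ is prime to $p$.

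The next lemma is well known and holds in any residue characteristic.

\begin{lemma}\label{tame}
Suppose that every central division algebra of degree $p$ over the residue field $k$ of $M$ is cyclic. Then every tame central division algebra $D$ of degree $p$ over $M$ is cyclic. The hypothesis holds if $k$ has characteristic $p$ and $p$-rank at most $1$, or if $k$ is a complete discretely valued field of characteristic $0$ with perfect residue field of characteristic $p$.
\end{lemma}

\begin{proof}
By ([JW], 5.1), $D$ is defectless, and the centre $Z$ of its residue algebra $\overline D$ is Galois over $k$, of degree equal to the ramification index of $D$. Hence $p=[Z:k]\deg\overline D$. So either $Z/k$ is cyclic of degree $p$, or $\overline D$ is central of degree $p$ over $k$. In both cases $\overline D$ contains a cyclic extension of $k$ of degree $p$. A lift of a primitive element generates an unramified cyclic extension of $M$ of degree $p$ in $D$.

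If $k$ is perfect of characteristic $p$, then $\Brp(k)=0$. If $k$ has $p$-rank $1$, then an algebra of degree $p$ is split by the simple extension $k^{1/p}$ of degree $p$, and is therefore cyclic ([A], Ch. VII). In the last case all Brauer classes over $k$ are tame, and the first part of the lemma applies to $k$.
\end{proof}

\begin{prop}\label{discrete}
Suppose that $M$ is discretely valued, with residue field of characteristic $p$ and $p$-rank $1$. Then every $\alpha\in\Brp(M)$ is tame or cyclic.
\end{prop}

\begin{proof}
Let $R$ be the valuation ring of $E$ and $\varpi$ a parameter, with $v(\varpi)=1$. We use the chart $(R,E^*)$. Put $H_0=\Brp(E)$ and $H_i=H(\nn^i)$ for $i\geq1$. Let $\pi$ be a parameter of $M$ and $u\in M$ a unit whose residue is not a $p^{\rm th}$ power. Since $[E:M]$ is prime to $p$, the elements $u,\pi$ satisfy (\ref{basis})(ii). Suppose that $\alpha$ is not tame. Then $\alpha_E\in H_i\setminus H_{i+1}$ for some $i<N$. Put $f=u$ if $p\nmid i$, and $f=\pi$ if $p\mid i$.

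We claim that $\alpha_E\equiv(x,f)$ modulo $H_{i+1}$ for a unit $x$ with $v(1-x)\geq i$. For $i=0$ this follows from (\ref{basis}), since $H_0$ is generated by symbols ([MS]). Let $i>0$. Then $\alpha_E\equiv(1-y,u)+(1-y',\pi)$ with $y,y'\in\nn^i$.

Suppose that $p\nmid i$. If $v(y')>i$, the second symbol lies in $H_{i+1}$. If $v(y')=i$, then $\pi$ is a product of a power of $y'$, a unit and a $p^{\rm th}$ power. So the second symbol lies in $(1+\nn^i,R^*)$, and (\ref{basis}) gives the claim.

Suppose that $p\mid i$. Write $y\equiv\sum_{j=0}^{p-1}c_j^pu^j$ modulo $\nn^{i+1}$, with $v(c_j^p)\geq i$. Then
$$1-y\equiv(1-c_0)^p\prod_{j=1}^{p-1}(1-c_j^pu^j)\pmod{\nn^{i+1}}.$$
Each factor has trivial symbol with $u$. Hence $(1-y,u)\in H_{i+1}$, and the claim follows.

Put $g=P_1(x)$. By (\ref{proj}), $\alpha_E\equiv(g,f)$ modulo $H_{i+1}$. Write $m=\varpi^ic$ with $c\in R$. Since $\alpha_E\notin H_{i+1}$, we have $g\notin E^{*p}(1+\nn^{i+1})$. So $c$ is a unit, and its residue is not a $p^{\rm th}$ power if $p\mid i$. In that case the residue of $\mu/\varpi^i$, which is $\bar c$ or $\bar c/(1-\bar c)$, is not a $p^{\rm th}$ power either. By (\ref{basis})(ii), the pair $\pair{g}{f}$ is regular in all cases. Since $H_{i+1}=H(m\nn)$, the class $\alpha$ is cyclic by (\ref{absorb}).
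\end{proof}

\section{A chain lemma}

From now on $K$, $\kappa$ and $F$ are as in Theorem 2. Let $T$ be the valuation ring of $K$ and $L=F(\zeta)$. Let $v$ be a valuation on $L$ which extends that of $K$ and whose residue field is algebraic over $\kappa$. Let $M$ and $E=M(\zeta)$ be the completions of $F$ and $L$, and put $\Gamma=v(E^*)$. The group $\Delta=\mathrm{Gal}(E/M)$ acts on $L$. The operators $P_0$, $P_1$, $\varepsilon$ and (\ref{proj}) therefore apply to $L/L^\Delta$ as well as to $E/M$.

By {\it coordinates} at $v$ we mean a triple $(A,s,t)$ with the following properties.

\begin{itemize}
\item $A$ is a $\Delta$-stable regular local ring of dimension $2$ with field of fractions $L$, which contains $T$ and is dominated by $v$.
\item The maximal ideal of $A$ is $\nn=(s,t)$, and $\sigma(s)/s$ and $\sigma(t)/t$ are $(p-1)^{\rm st}$ roots of unity for all $\sigma\in\Delta$.
\item The group $G=A^*s^{\ZZ}t^{\ZZ}$ contains $p$.
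\end{itemize}

Then $(A,G)$ is a chart with perfect residue field, and $\sigma(z)/z\in A^*$ for all $z\in G$. A {\it monomial} is an element $s^it^j$ with $i,j\geq0$.

\begin{lemma}\label{coord}
Let $S\subset L^*$ be a finite set. There are coordinates at $v$ such that $S\subset G$ and every $x\in S$ with $v(x)\geq0$ lies in $A$.
\end{lemma}

\begin{proof}
Enlarge $S$ so that it is $\Delta$-stable and contains $p$. Start with a normal projective model of $L$ over $T$ on which $\Delta$ acts. Resolution of singularities ([Li]), followed by blowing up $\Delta$-stable finite sets of closed points, gives a regular model with an action of $\Delta$ on which the elements of $S$ are morphisms to $\mathbf P^1$ and the union of their divisors has strict normal crossings. The centre of $v$ is a closed point. After blowing it up once more, we may assume that $\Delta$ preserves each branch of this union at the centre.

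Let $A$ be the local ring at the centre, and let $s,t$ be regular parameters which include equations of these branches. Since $|\Delta|$ divides $p-1$ and $\ZZ_p\subset T$, every element of a $\Delta$-stable ideal is a sum of eigenvectors lying in that ideal. We replace $s$, and then $t$, by a suitable one of its components.
\end{proof}

In the rest of this section $\Gamma$ has rational rank $2$. (By Abhyankar's inequality, this already forces the residue field to be algebraic over $\kappa$.) When applying (\ref{coord}), we include in $S$ two elements with independent values. Then $v(s)$ and $v(t)$ are independent over $\QQ$. Modulo any power of $\nn$, an element of $A$ is a sum of distinct monomials with unit coefficients. So every nonzero $x\in A$ satisfies $x\sim us^it^j$ for some $u\in A^*$ and $i,j\geq0$. Consequently $\Gamma=\ZZ v(s)\oplus\ZZ v(t)$, and:

\begin{itemize}
\item[(a)] $v$ takes only finitely many values $\leq N$ on $A$;
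\item[(b)] an element of $G$ which has the same value as an element of $\nn$ lies in $\nn$;
\item[(c)] if $x\in E^*$ and $v(x)\in p\Gamma$, then $x\sim c^p$ for some $c\in G$.
\end{itemize}

Since $L$ is dense in $E$, we can move any $x\in E\setminus\{0,1\}$ into $L$ without changing $v(x)$, $v(1-x)$ or the class of $x$ modulo $p^{\rm th}$ powers. The same holds for $F\subset M$. We do this tacitly before choosing coordinates.

For $f\in E^*$, put $\Gamma_f=\ZZ v(f)+p\Gamma$. Call a pair $\pair{g}{f}$ {\it wild} if $v(g)\geq0$, $v(m)<N$, and $v(f)$ and $v(\mu)$ generate $\Gamma/p\Gamma$. Its {\it level} is $v(m)$. If the level is $0$, then $v(g)\notin\Gamma_f$. If it is positive, then $v(m)=v(\mu)\notin\Gamma_f$.

\begin{lemma}\label{nonzero}
{\rm (i)} If $\pair{g}{f}$ is wild, then $(g,f)\neq0$.

{\rm (ii)} Let $x,z\in E^*$ with $v(1-x)\geq N$. If $v(z)\in p\Gamma$, then $(x,z)=0$. The same conclusion holds if $(x,z)$ is split by $E(\sqrt[p]{f})$ for some $f$ with $v(f)\notin p\Gamma$ and $v(z)\notin\Gamma_f$.
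\end{lemma}

\begin{proof}
For $v(f)\notin p\Gamma$, the field $E'=E(\sqrt[p]{f})$ has value group $\frac1p\Gamma_f$ and the same residue field as $E$.

(i) Suppose that $g$ is a norm from $E'$. Then $v(g)\in\Gamma_f$, so the level is positive. Hence $g=\Nm(1+y)$ with $v(y)>0$. Writing elements of $E'$ in the powers of $\sqrt[p]{f}$, we see that $v(\mathrm{Tr}(y^i))\geq v(p)+iv(y)$. By Newton's formulas,
$$v\bigl(g-1-\Nm(y)\bigr)\geq v(p)+v(y).$$
If $pv(y)<N$, this gives $v(m)=pv(y)\in\Gamma_f$. Otherwise it gives $v(m)\geq N$. Both are impossible.

(ii) The extension $E(\sqrt[p]{x})$ is unramified. If $v(z)\in p\Gamma$, then $z$ is a $p^{\rm th}$ power times a principal unit, and so it is a norm. In the second situation, suppose that $x\notin E^{*p}$. Then $E'(\sqrt[p]{x})/E'$ is unramified of degree $p$, and its norms have values in $\Gamma_f$. So $z$ is not a norm, a contradiction.
\end{proof}

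\begin{lemma}\label{level}
Let $\pair{g}{f}$ be wild of level $\gamma$. Then $(g,f)$ is not a sum of symbols $(1+y,z)$ with $v(y)>\gamma$. In particular, wild pairs with the same symbol have the same level.
\end{lemma}

\begin{proof}
Suppose that $(g,f)=\sum(1+y_i,z_i)$ with $v(y_i)>\gamma$. Choose coordinates such that $g\in A$, the elements $g,m,f,z_i$ lie in $G$, and $y_i/m\in\nn$. The pair is regular by (\ref{basis})(i), and $0\in(g,f)+H(m\nn)$. By (\ref{absorb}) there is a wild pair with trivial symbol. This contradicts (\ref{nonzero}).
\end{proof}

\begin{lemma}\label{reduce}
Let $g,f\in E^*$. There exists $h\in E^*$ with $(h,f)=(g,f)$ such that either $v(1-h)\geq N$, or
$$v(h)\geq0,\qquad v(1-h)<N,\qquad v((1-h)/h)\notin\Gamma_f.$$
If $f=1$, we can take $h\in gE^{*p}$.
\end{lemma}

\begin{proof}
If $v(g)\notin\Gamma_f$, multiply $g$ by a $p^{\rm th}$ power to make its value positive. Otherwise, multiplying by a power of $f$ and a $p^{\rm th}$ power, we may assume that $v(1-g)>0$. Choose coordinates with $f\in G$ and $1-g\in\nn$.

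Suppose that $v(1-g)$ is less than $N$ and lies in $\Gamma_f$. By (b) and (c), $1-g\sim c^pf^j\in\nn$ for some $c\in G$ and $0\leq j<p$, where we take $j=0$ if $f=1$. If $j\neq0$, divide $g$ by $1-c^pf^j$. If $j=0$, then $c\in\nn$, and we divide $g$ by $(1-c)^p$. This preserves $(g,f)$, keeps $g$ in $1+\nn$, and increases $v(1-g)$. By (a), the process stops.
\end{proof}

The following is Theorem 4.

\begin{theorem}\label{chain}
If $\Gamma$ has rational rank $2$, then any two presentations of a class $\alpha\in\Brp(M)$ are equivalent.
\end{theorem}

\begin{proof}
If $\alpha=0$, every presentation $\pair{g}{f}$ is equivalent to $\pair{1}{1}$ through $\pair{g}{1}$. Assume that $\alpha\neq0$. We repeatedly use that $(g,P_0(\mu))=0$ for admissible $g$, by (\ref{proj}). Call a presentation $\pair{g}{f}$ {\it normal} if $v(f)\notin p\Gamma$ and either it is wild or $v(1-g)\geq N$.

\vskip 2mm
{\it Step 1: passing to normal presentations.}
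Suppose that $v(f)\in p\Gamma$. By (\ref{reduce}) with second entry $1$, we can change $g$ by a $p^{\rm th}$ power so that $v(m)\geq N$ or $v(\mu)\notin p\Gamma$. The first case would give $\alpha=0$ by (\ref{nonzero})(ii). So, replacing $f$ by $fP_0(\mu)$, we may assume that $v(f)\notin p\Gamma$.

Now take $h$ as in (\ref{reduce}). Then $\pair{P_1(h)}{f}$ is a presentation linked to $\pair{g}{f}$, and we claim that it is normal. This is clear if $v(1-h)\geq N$ or if $\Delta$ is trivial. Suppose that $\Delta\neq1$ and that $\pair{h}{f}$ is wild of level $\gamma$. Then $\sum n_\sigma\equiv0$ modulo $p$, so $P_1(h)$ is a $p^{\rm th}$ power times a principal unit. By (\ref{level}), $\gamma>0$. Hence $v(1-P_1(h))\geq\gamma$, and equality holds by (\ref{level}). This proves the claim. Note that this last operation does not change $f$.

\vskip 2mm
{\it Step 2: matching the values of the second entries.}
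Let $\pair{g}{f}$ and $\pair{g_1}{f_1}$ be normal presentations of $\alpha$. By (\ref{level}), either both are wild of the same level $\gamma$, or neither is wild. We modify the first so that $v(f)\equiv v(f_1)$ modulo $p\Gamma$.

Suppose that $\gamma=0$. Since $g$ is admissible and $v(g)\notin p\Gamma$, the group $\Delta$ is trivial. The substitutions $f\mapsto fg$ and $g\mapsto gf$ generate the action of $\mathrm{SL}_2(\ZZ/p)$ on the basis $v(g),v(f)$ of $\Gamma/p\Gamma$. This gives what we want.

In the other cases $v(m)>0$, and we may assume that $v(f_1)\equiv kv(f)$ with $k$ prime to $p$. If $\gamma>0$, this is achieved by multiplying $f$ by a power of $P_0(\mu)$. If neither pair is wild, it holds by (\ref{nonzero})(ii), because $E(\sqrt[p]{f_1})$ splits $(g,f)\neq0$. Since $v(M^*)$ is dense in $\mathbf R$, there is $c\in M^*$ such that $y=(\lambda c)^pf$ satisfies $0<v(y)<v(m)$. We have $(1-y,f)=0$ and $\sigma(y)\sim\omega(\sigma)y$. So $g'=gP_1(1-y)$ satisfies $(g',f)=\alpha_E$ and $v(1-g')=v(y)\equiv v(f)$. The equivalent presentation $\pair{g'}{fP_0(1-g')^{k-1}}$ has the required property.

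By Step 1 we can make $\pair{g}{f}$ normal again. The index of $v(M^*)$ in $\Gamma$ is prime to $p$, and the residue field of $M$ is perfect. So, after changing $f_1$ by a $p^{\rm th}$ power,
$$f_1=f(1-a),\qquad a\in M,\quad v(a)>0.$$
Put
$$\beta=(g,1-a)=(g/g_1,f_1).$$
If $\beta=0$, then $\pair{g}{f}$, $\pair{g}{f_1}$, $\pair{g_1}{f_1}$ is the desired chain. By (\ref{nonzero})(ii), this happens if $\pair{g}{f}$ is not wild. So assume that it is wild. By $(*)$,
$$\beta=(1-ma,\mu(1-a)).$$
Since $E(\sqrt[p]{f_1})$ splits $\beta$ and $v(\mu)\notin\Gamma_{f_1}$, we also get $\beta=0$ from (\ref{nonzero})(ii) if $v(ma)\geq N$.

\vskip 2mm
{\it Step 3: increasing $v(a)$.}
Choose coordinates with $g,m,f\in G$, $g\in A$, $\lambda^p/m\in A$ and $a\in\nn$. Suppose that $v(ma)<N$. We shall construct an equivalent presentation $\pair{g'}{f'}$ with
$$g'\in g(1+m\nn),\qquad f'=f(1-a'),\qquad a'\in\nn,\quad a'\sim a.$$
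It is wild, $1-g'\in m(1+\nn)$, and it satisfies the same conditions in the same coordinates, with $a$ replaced by $(a-a')/(1-a')$. This element has larger value than $a$. By (a), we reach $v(ma)\geq N$ after finitely many repetitions, and the theorem follows.

Write $v(ma)\equiv jv(f)+kv(\mu)$ modulo $p\Gamma$, with $0\leq j,k<p$.

Suppose that $j\neq0$ and $k=0$. Then $\pair{1-ma}{\mu(1-a)}$ is a wild pair with symbol $\beta$, whose level is positive and lies in $\Gamma_f$. Apply (\ref{reduce}) to $(g/g_1,f_1)$. By (\ref{level}), we get a wild pair $\pair{h}{f_1}$ of the same level. This level does not lie in $\Gamma_{f_1}=\Gamma_f$, a contradiction. So this case does not occur.

Suppose that $j=0$. It suffices to find $b\in\nn$ with $b\sim a$ and $(g,1-b)=0$, for then we take $g'=g$ and $f'=fP_0(1-b)$. Choose $c\in G$ with $ma\sim c^p\mu^k$. By (b), $b_0=c^p\mu^k/m$ lies in $\nn$.

If $k\neq0$, put $b_{i+1}=b_0(1-b_i)^k$. Then $b_i\in\nn$, $b_i\sim a$, and $b_{i+1}/b_i$ tends to $1$. So for $b=b_i$ with $i$ large, $mb$ and $(\mu(1-b))^k$ agree modulo $E^{*p}$. By $(*)$, $k(g,1-b)=(1-mb,mb)=0$.

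If $k=0$, define $b$ by $1-mb=(1-c)^p$. Then $b\sim a$, and $(g,1-b)=0$ by $(*)$. We have $c^p=mb_0\in\nn$, and $(pc/m)^p$ is a unit times $(\lambda^p/m)^{p-1}b_0\in\nn$. Since $A$ is normal, $c$ and $pc/m$ lie in $\nn$. Hence $b\in\nn$.

Finally suppose that $j\neq0$ and $k\neq0$. We first note that $\sigma(m)\sim\omega(\sigma)m$ for $\sigma\in\Delta$. At level $0$ the group $\Delta$ is trivial. At positive level, failure of this relation would make $\sigma(g)g^{-\omega(\sigma)}$ a $p^{\rm th}$ power $1+x$ with $v(x)=v(m)$. This is impossible, since $0<v(m)<N$ and $v(m)\notin p\Gamma$.

Choose an integer $r$ with $jr\equiv k$ modulo $p$, and put $f_2=fP_0(\mu)^r$. Then $jv(f_2)\equiv v(ma)$ modulo $p\Gamma$. So there is $c\in G$ with $y=c^pf_2^j\sim ma/r$. We have $y\in m\nn$ by (b), $(1-y,f_2)=0$, and $\sigma(y)\sim\omega(\sigma)y$. Hence $P_1(1-y)=1-y'$ with $y'\in m\nn$ and $y'\sim y$. Put
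$$g'=g(1-y'),\qquad \mu'=(1-g')/g',\qquad f'=f_2P_0(\mu')^{-r}.$$
By (\ref{proj}), the pairs $\pair{g}{f}$, $\pair{g}{f_2}$, $\pair{g'}{f_2}$, $\pair{g'}{f'}$ form a chain of linked presentations. Moreover,
$$\frac{\mu'}{\mu}=1+\frac{y'}{m(1-y')},\qquad \frac{y'}{m(1-y')}\sim\frac ar .$$
Therefore $f'/f=P_0(\mu'/\mu)^{-r}=1-a'$ with $a'\in\nn$ and $a'\sim a$, as required.
\end{proof}

\section{Cyclicity over the completions}

We keep the notation of the beginning of \S 3, with no condition on the rational rank of $\Gamma$. Fix $\alpha\in\Brp(F)$. In this section the groups $H(I)$ attached to coordinates $(A,s,t)$ are taken in $\Br(L)$. We also need the smaller groups
$$\Hf(I)=(1+I,A^*s^{\ZZ})+(1+(I\cap tA),t)\subset H(I).$$
Since $A^*=A^{*p}(1+sA)(1+tA)$, we get from (\ref{comm})
\begin{equation}\tag{$**$}
(1+I,A^*)\subset\Hf(I\nn),\qquad(1+I,1+sA)\subset\Hf(sI).
\end{equation}
Two elements of $s^{\ZZ}t^{\ZZ}$ are {\it independent} if they generate this group modulo $p^{\rm th}$ powers. A {\it term} with monomial $q\neq1$ is a symbol $(1-c^pq,z)$, where $c\in A^*$, $z\in\{s,t\}$, and $q,z$ are independent.

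\begin{lemma}\label{monomial}
Let $I\subset\nn$ be an ideal generated by monomials and $q=s^it^j$ one of its minimal generators. Let $I'$ be the ideal generated by all the other monomials in $I$. If $q=q_0^p$ for a monomial $q_0$, assume that $pq_0\in I'$. Then every $\beta\in H(I)$ is congruent modulo $H(I')$ to $0$ or to a term with monomial $q$. The same holds with $\Hf$ in place of $H$, and in that case a term occurs only if $j\geq1$.
\end{lemma}

\begin{proof}
We have $I\nn\subset I'$. By $(**)$, $\beta\equiv(1+y_1,s)+(1+y_2,t)$ with $y_1,y_2\in I$. Since $A/\nn$ is perfect, we may replace $y_l$ by $-c_l^pq$ with $c_l\in A$. In the case of $\Hf$ we have $y_2\in tA$. If $j\geq1$, all the changes made to $y_2$, here and below, lie in $tA$. If $j=0$, then $I\cap tA\subset I'$ and we take $c_2=0$.

If $q=q_0^p$, then $1-c_l^pq\in(1-c_lq_0)^p(1+pq_0A)$, and so $\beta\equiv0$. Otherwise we use the Steinberg relation
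$$i(1-c^pq,s)+j(1-c^pq,t)=0.$$
If $p\nmid j$, it gives $\beta\equiv(1-c^pq,s)$ for some $c\in A$. If $p\mid j$, then $p\nmid i$, and it gives $\beta\equiv(1-c^pq,t)$ with $c=c_2$. This is a term if $c$ is a unit, and it is congruent to $0$ if not.
\end{proof}

\begin{lemma}\label{leading}
Suppose that $\alpha_L\equiv(1-cq,z)$ modulo $H(J)$, where $c\in A^*$, $q$ is a monomial with $0<v(q)<N$, $z\in\{s,t\}$ is independent of $q$, and $J$ is generated by monomials of value greater than $v(q)$. Then $\alpha_M$ is cyclic.
\end{lemma}

\begin{proof}
We may assume that $q\nn\subset J$. Let $q_1,\dots,q_r$ be monomials generating $J$. Put $f=P_0(z)$, which agrees with $z$ modulo $G^p$, and $g=P_1(1-cq)=1-c'q$, where $c'\in A$. Applying $\varepsilon$, we get $\alpha_L\equiv(g,f)$ modulo $H(J)$.

We claim that $c'$ is a unit. If not, then $\alpha_L\in H(J)$, and hence $(1-cq,z)\in H(J)$. Let $w$ be the monomial valuation on $A$ for which $w(s)$ and $w(t)$ are independent over $\QQ$ and close to $v(s)$ and $v(t)$. As $p\in G$, we still have $w(q)<pw(p)/(p-1)$ and $w(q_l)>w(q)$ for all $l$. Up to scaling, $w$ extends the valuation of $K$, and its value group is $\ZZ w(s)\oplus\ZZ w(t)$. The pair $\pair{1-cq}{z}$ is wild of level $w(q)$ over the completion of $L$ at $w$. This contradicts (\ref{level}).

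Let $R$ be the localisation of $A[q_1/q,\dots,q_r/q]$ at the centre of $v$. Its maximal ideal $\nn_R$ is generated by $s$, $t$ and the $q_l/q$, and its residue field is $A/\nn$. So $(R,R^*s^{\ZZ}t^{\ZZ})$ is a $\Delta$-stable chart in $E$. By (\ref{basis})(i), the pair $\pair{g}{f}$ is regular on it. Since $J\subset q\nn_R$, the lemma follows from (\ref{absorb}).
\end{proof}

When $\Gamma$ has rational rank $1$, several monomials can have the same value, and we must change coordinates to isolate one of them. Write $v(s)/v(t)=a/b$ with coprime positive integers $a,b$, and choose integers $a',b'$ with $aa'+bb'=1$. Put
$$s_1=s^{a'}t^{b'},\quad \theta=t^as^{-b},\qquad\text{so that}\qquad s=s_1^a\theta^{-b'},\quad t=s_1^b\theta^{a'}.$$
Then $v(s_1)=v(s)/a$ and $v(\theta)=0$. The ring $A[s_1,\theta^{\pm1}]/(s_1)$ is generated by $\theta^{\pm1}$ over $A/\nn$. It is a Laurent polynomial ring, since $\theta$ has transcendental residue for the monomial valuation with weights $a,b$.

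Let $A_1$ be the localisation of $A[s_1,\theta^{\pm1}]$ at the centre of $v$. As the residue field of $v$ is algebraic over $\kappa$, the ring $A_1/(s_1)$ is the local ring of $(A/\nn)[\theta^{\pm1}]$ at a maximal ideal. Thus $A_1$ is a $\Delta$-stable regular local ring of dimension $2$. Choose an eigenvector $t_1$ for $\Delta$ such that its maximal ideal is $\nn_1=(s_1,t_1)$. We call the coordinates $(A_1,s_1,t_1)$ a {\it transform} of $(A,s,t)$ of {\it index} $a$, and we write $\Hf_1$ for their groups $\Hf$. Note that
$$G\subset A_1^*s_1^{\ZZ},\qquad \nn\subset s_1A_1 .$$

Now consider coordinates with $p\in A^*s^{\ZZ}$. For $j\geq1$, we say that $\alpha$ {\it has order $j$} in these coordinates if
$$\alpha_L\equiv(1-cs^it^j,z)\pmod{\Hf(I_{ij})},\qquad I_{ij}=(s^it^{j+1},s^{i+1}),$$
for some $i\geq0$ with $v(s^i)<N$, some $c\in A^*$, and some $z\in\{s,t\}$ independent of $s^it^j$. We may then take $c$ to be a $p^{\rm th}$ power. We do not need to know that $j$ is unique.

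\begin{prop}\label{order}
Suppose that $\Gamma$ has rational rank $1$ and that $\alpha_M$ is not tame. Let $(A,s,t)$ be coordinates with $p\in A^*s^{\ZZ}$ and $\alpha_L\in\Hf(\nn)$, and let $(A_1,s_1,t_1)$ be a transform of index $a$. Then $\alpha$ has some order $j_1$ in $(A_1,s_1,t_1)$. If $\alpha$ has order $j$ in $(A,s,t)$, we can take
$$j_1-1\leq(j-1)/a .$$
\end{prop}

\begin{proof}
For the first assertion put $I=\nn$ and $\beta=\alpha_L$. For the second put $I=I_{ij}$ and $\beta=\alpha_L-(1-cs^it^j,z)$. Apply (\ref{monomial}) to $\beta\in\Hf(I)$ repeatedly, removing the finitely many monomials of $I$ of value less than $N$ in order of nondecreasing value.

We check the hypothesis of (\ref{monomial}) for such a monomial $q=q_0^p$. Since $v(q)<N$, we have $v(pq_0)>v(q)$. If $s^l$ is the power of $s$ in $q$, then $v(s^l)<N$, so that $s^{l+1}$ divides $pq_0$. Thus $pq_0$ is a unit times a monomial of $I$ which has not yet been removed.

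We obtain $\alpha_L$ as a sum of terms with distinct monomials of value less than $N$, all divisible by $t$, plus an element of $H(J)$, where $J$ is generated by monomials of value at least $N$. At least one term occurs, because $\alpha_M$ is not tame. Let $\Sigma$ be the set of those monomials of least value which occur. They have the form $s_1^d\theta^k$, with a common $d\geq1$ and distinct exponents $k$, and $v(s_1^d)<N$.

In the situation of the second assertion, a monomial $s^{i'}t^{j'}\in\Sigma$ has $i'\geq i$ and value at most $v(s^it^j)$. Hence $1\leq j'\leq j$. Increasing $k$ by $1$ increases $j'$ by $a$. So the exponents $k$ lie in an interval of length at most $(j-1)/a$.

Put $z_1=\theta$ if $p\nmid d$, and $z_1=s_1$ if $p\mid d$. In the second case all the exponents $k$ are prime to $p$, since the monomial of a term is not a $p^{\rm th}$ power. So $z_1$ is independent of every $q\in\Sigma$. By the Steinberg relation, a term $(1-c^pq,z)$ with $q\in\Sigma$ is a multiple, prime to $p$, of $(1-c^pq,z_1)$. All the other terms, and $H(J)$, lie in $\Hf_1(s_1^{d+1}A_1)$. Therefore
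$$\alpha_L\equiv(1-s_1^d\Phi,z_1)\pmod{\Hf_1(s_1^{d+1}A_1)},\qquad\Phi=\sum_kc_k\theta^k,$$
where $k$ runs through the above exponents and $c_k\in A^*$. Until further notice, congruences are modulo this group.

Let $\overline\Phi$ be the image of $\Phi$ in the discrete valuation ring $A_1/(s_1)$. Let $\rho$ be the order of vanishing of $\overline\Phi$ if $p\nmid d$, and of $d\overline\Phi/d\theta$ if $p\mid d$. In each case this is a nonzero Laurent polynomial in $\theta$. So $\rho$ is finite, and $\rho\leq(j-1)/a$ in the situation of the second assertion. We show that $\alpha$ has order $\rho+1$. Put $q_1=s_1^dt_1^{\rho+1}$.

Suppose that $p\mid d$. As $A/\nn$ is perfect, $d\theta$ and $dt_1$ differ by a unit on $A_1/(s_1)$. So the first exponent prime to $p$ in the expansion of $\overline\Phi$ in powers of $t_1$ is $\rho+1$. Hence $\Phi$ is congruent to $Q^p+ut_1^{\rho+1}$ modulo $s_1$, with $Q\in A_1$ and $u\in A_1^*$. Since $v(s_1^d)<N$,
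$$1-s_1^d\Phi\in(1-s_1^{d/p}Q)^p\,(1-uq_1)\,(1+s_1^{d+1}A_1).$$
Thus $\alpha_L\equiv(1-uq_1,s_1)$. The elements $q_1,s_1$ are independent because $p\nmid\rho+1$.

Suppose that $p\nmid d$. Write $\theta=c^p(1-x)$ with $c\in A_1^*$ and $x\in\nn_1$. Modulo $s_1$, the derivative $dx/d\theta=-c^{-p}$ is a unit, so $x$ is a parameter of $A_1/(s_1)$. Hence $1-x\in(1-ut_1)(1+s_1A_1)$ for a unit $u$. Also, $\Phi$ is congruent to $u't_1^\rho$ modulo $s_1$ for a unit $u'$. By $(**)$ and (\ref{identity}),
$$\alpha_L\equiv(1-u's_1^dt_1^\rho,\ 1-ut_1)=-(1-uu'q_1,\ u''t_1)$$
with $u''$ a unit. By $(**)$, the contribution of $u''$ lies in $\Hf_1(q_1\nn_1)$. So $\alpha_L$ is congruent to $((1-uu'q_1)^{-1},t_1)$ modulo $\Hf_1(q_1t_1A_1+s_1^{d+1}A_1)$. The elements $q_1,t_1$ are independent because $p\nmid d$. This completes the proof.
\end{proof}

We can now prove Theorem 3.

\begin{theorem}\label{local}
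Let $\alpha\in\Brp(F)$, and let $M$ be the completion of $F$ at a valuation $v$ extending that of $K$. Then $\alpha_M$ is tame or cyclic.
\end{theorem}

\begin{proof}
If the residue field of $v$ is transcendental over $\kappa$, then $v$ extends a Gauss valuation on a rational subfield of $F$. So $v$ is discrete and its residue field has $p$-rank $1$, and (\ref{discrete}) applies. If $v$ is discrete with algebraic, hence perfect, residue field, then $\alpha_M$ is tame. We may thus assume that $v$ is not discrete, that its residue field is algebraic over $\kappa$, and that $\alpha_M$ is not tame.

Extend $v$ to $L$. By ([MS]), $\alpha_L$ is a sum of symbols. Choose coordinates such that all their entries lie in $G$. Since $A^*=A^{*p}(1+\nn)$, we have
$$\alpha_L\equiv\nu(s,t)\pmod{H(\nn)},\qquad 0\leq\nu<p.$$

Suppose that $\Gamma$ has rational rank $2$, and take $v(s),v(t)$ independent. If $\Delta\neq1$, then $P_1(s)$ is a $p^{\rm th}$ power and $\varepsilon(s,t)=(P_1(s),P_0(t))=0$. So we may take $\nu=0$. If $\Delta=1$ and $\nu\neq0$, then $\pair{s}{t^\nu}$ is a regular pair with $m$ a unit, and $\alpha_M$ is cyclic by (\ref{absorb}). There remains the case $\alpha_L\in H(\nn)$. Apply (\ref{monomial}) to the monomials of value less than $N$, in increasing order of value. Its hypothesis holds because $p\in G$ and $v(pq_0)>v(q_0^p)$ whenever $v(q_0^p)<N$. Since $\alpha_M$ is not tame, a term appears. Distinct monomials have distinct values, so (\ref{leading}) applies to the first such term.

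Suppose that $\Gamma$ has rational rank $1$. After one transform, $p$ and all the entries of our symbols lie in $A^*s^{\ZZ}$. Then $\alpha_L\in\Hf(\nn)$. Let $(A_r,s_r,t_r)$, $r\geq1$, be successive transforms. We claim that infinitely many of them have index at least $2$. Otherwise $v(s_r)$ is equal to a constant $\delta>0$ for $r\geq r_0$. A nonunit of $A_r$ is divisible by $s_{r+1}$ in $A_{r+1}$. So a nonzero element of $A_{r_0}$ becomes a unit after finitely many such divisions, and its value lies in $\ZZ\delta$. This is impossible, as $v$ is not discrete.

A class which has an order lies in $\Hf(\nn)$, so (\ref{order}) applies at every stage. By the claim, $\alpha$ has order $1$ in some transform, which we again call $(A,s,t)$. Thus
$$\alpha_L\equiv(1-cq,z)\pmod{\Hf(I_{i1})},\qquad q=s^it.$$
Let $\lambda^p\in A^*s^e$, so that $i<e$ and $v(s^e)=N$. Apply (\ref{monomial}) to the monomials $s^{i+1},\dots,s^{e-1}$ in turn. Its hypothesis holds as in (\ref{order}), and no term appears, since these monomials are not divisible by $t$. Hence the congruence holds modulo $H(J)$, where $J=(qs,qt,s^e)$. If $v(q)\geq N$, then $\alpha_M$ is tame. So $v(q)<N$, and $\alpha_M$ is cyclic by (\ref{leading}).
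\end{proof}

\section{The main theorem}

Replacing $K$ by its algebraic closure in $F$, we write $F=K(X)$ for a smooth, projective, geometrically connected curve $X$. Let $\Xan$ be the associated Berkovich curve. It is compact and Hausdorff. A point $x\in\Xan$ is either a closed point of $X$, which defines a discrete valuation on $F$, or a valuation on $F$ extending that of $K$. In both cases $F_x$ denotes the completion. The points of type 3 are the valuations of rational rank $2$. We use the following results.

\begin{itemize}
\item[(A)] The field $\mathscr M_x$ of germs of meromorphic functions at $x$ is henselian, with completion $F_x$. It equals the local ring at $x$ unless $x$ is a closed point of $X$ ([B2], \S 2).
\item[(B)] Line bundles on $\Xan$ are algebraic, and the field of meromorphic functions on $\Xan$ is $F$ ([B1], \S\S 3.4, 3.6).
\item[(C)] Every open cover of $\Xan$ is refined by a finite cover by affinoid domains, any two of which meet in a finite set of points of type 3 ([Me], \S 2).
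\item[(D)] A Brauer class over a function field in one variable over $K$ is zero if it is zero over the completion at every discrete valuation ([CTPS], 4.3).
\end{itemize}

\begin{lemma}\label{approx}
Let $S\subset\Xan$ be a finite set.

{\rm (i)} The map $H^1(F,\ZZ/p)\to\prod_{x\in S}H^1(F_x,\ZZ/p)$ is surjective.

{\rm (ii)} Let $\chi\in H^1(F,\ZZ/p)$ and $f\in F^*$. For $x\in S$, let $\pair{\chi_x}{f_x}$ be a presentation of $(\chi,f)_{F_x}$ which is equivalent to $\pair{\chi}{f}$. Then there exist $\chi'\in H^1(F,\ZZ/p)$ and $f'\in F^*$ such that $(\chi',f')=(\chi,f)$ in $\Br(F)$, and such that $\chi'_{F_x}=\chi_x$ and $f'\in f_xF_x^{*p}$ for all $x\in S$.
\end{lemma}

\begin{proof}
By inserting trivial steps, we may assume in (ii) that all the chains have the same length and change the two entries alternately. It is therefore enough to treat a single step.

Suppose that $h_x\in F_x^*$ and $(\chi,h_x)=0$ for $x\in S$. Let $C$ be the cyclic \'etale $F$-algebra of degree $p$ given by $\chi$. Then $h_x$ is a norm from $C\otimes F_x$. By weak approximation in $C$, there is a norm $h\in F^*$ from $C$ with $h\in h_xF_x^{*p}$ for all $x\in S$. We replace $f$ by $fh$.

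Suppose that $\psi_x\in H^1(F_x,\ZZ/p)$ and $(\psi_x,f)=0$ for $x\in S$. Over each completion $L_w$ of $L$ above $x$, the character $\psi_x$ is the Kummer class of a norm from $L_w[Y]/(Y^p-f)$. Approximating as before, we find $\psi'\in H^1(L,\ZZ/p)$ with $(\psi',f)=0$ which agrees with $\psi_x$ over each such $L_w$. Put $\psi=[L:F]^{-1}\mathrm{cor}_{L/F}(\psi')$. Then $(\psi,f)=0$ and $\psi_{F_x}=\psi_x$. We replace $\chi$ by $\chi+\psi$. Taking $f=1$ in this argument proves (i).
\end{proof}

\begin{lemma}\label{glue}
Let $U_1,\dots,U_r$ be a cover as in {\rm (C)}. Let $f_i\in F^*$ be such that $f_i/f_j\in F_x^{*p}$ for all $x\in U_i\cap U_j$. Then there exists $f\in F^*$ with $f/f_i\in F_x^{*p}$ for all $i$ and all $x\in U_i$.
\end{lemma}

\begin{proof}
Let $S$ be the finite set of points which lie in more than one $U_i$. Since the $U_i$ are closed, the sets $U_i\setminus S$ are open, and they are pairwise disjoint. For $y\in S$, let $f_y$ be one of the $f_i$ with $y\in U_i$. By (A), for each $i$ with $y\in U_i$ there is an invertible analytic function $h_{iy}$ near $y$ such that $f_i=h_{iy}^pf_y$. Choose pairwise disjoint open neighbourhoods $V_y$ on which these equations hold, such that $V_y$ meets only those $U_i$ which contain $y$.

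The sets $U_i\setminus S$ and $V_y$ form an open cover with no triple intersections. So the $h_{iy}$ define a line bundle. By (B), it has a nonzero rational section. This consists of invertible meromorphic functions $e_i$ on $U_i\setminus S$ and $e_y$ on $V_y$, with $e_i=h_{iy}e_y$ on the overlaps. The functions $f_i/e_i^p$ and $f_y/e_y^p$ glue, and by (B) they define an element $f\in F^*$. It has the required property.
\end{proof}

\begin{theorem}\label{main}
Let $\alpha\in\Brp(F)$. Suppose that the index of $\alpha_{F_x}$ divides $p$ for every $x\in\Xan$. Then $\alpha$ is cyclic.
\end{theorem}

\begin{proof}
Let $x\in\Xan$. The class $\alpha_{F_x}$ is tame or cyclic. This is (\ref{local}) unless $x$ is a closed point of $X$, in which case all classes over $F_x$ are tame. The residue field of $F_x$ is a finite extension of $K$, or a field of characteristic $p$ and $p$-rank at most $1$. By (\ref{tame}), $\alpha_{F_x}$ is cyclic in all cases.

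By (\ref{approx})(i) and the density of $F$, there are $\chi\in H^1(F,\ZZ/p)$ and $f\in F^*$ such that $\alpha-(\chi,f)$ vanishes over $F_x$. The Brauer group of a henselian field injects into that of its completion. So, by (A), this class vanishes over $\mathscr M_x$. A splitting of an algebra over $\mathscr M_x$ involves finitely many germs, and it extends to a neighbourhood of $x$. Hence $\alpha=(\chi,f)$ over $F_y$ for all $y$ near $x$.

By (C), we obtain a cover $U_1,\dots,U_r$, characters $\chi_i\in H^1(F,\ZZ/p)$ and elements $f_i\in F^*$ such that
$$\alpha_{F_x}=(\chi_i,f_i)_{F_x}\qquad\text{for all }x\in U_i .$$
The points which lie in more than one $U_i$ form a finite set $S$ of points of type 3. For each $x\in S$, fix a presentation of $\alpha_{F_x}$. By (\ref{chain}), it is equivalent to $\pair{\chi_i}{f_i}$ whenever $x\in U_i$. By (\ref{approx})(ii), we can change each pair $\pair{\chi_i}{f_i}$, without changing its class in $\Br(F)$, so that it induces the fixed presentation at every point of $S\cap U_i$.

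Now (\ref{glue}) gives $f\in F^*$ such that $\alpha_{F_x}=(\chi_i,f)_{F_x}$ for all $i$ and all $x\in U_i$. Put $F'=F(\sqrt[p]{f})$, and let $w$ be a discrete valuation of $F'$. Since $K$ is complete, the restriction of $w$ to $K$ is trivial or a multiple of the given valuation. So the completion $F'_w$ contains $F_x$ for some $x\in\Xan$. It also contains $\sqrt[p]{f}$, and hence it splits $\alpha$. By (D), $F'$ splits $\alpha$. Thus $\alpha$ is cyclic by (\ref{proj})(ii).
\end{proof}

\begin{cor}\label{degreep}
Let $K$ and $F$ be as in Theorem 2, with $p$ any prime. Then every central division algebra of degree $p$ over $F$ is cyclic.
\end{cor}

\begin{proof}
For $p=2$ this holds over every field. For $p$ odd it follows from (\ref{main}).
\end{proof}

\begin{cor}\label{algclosed}
Suppose in addition that $p$ is odd and $\kappa$ is algebraically closed. Then every element of $\Brp(F)$ is the class of a cyclic algebra of degree $p$.
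\end{cor}

\begin{proof}
By (\ref{local}) and (\ref{main}), it suffices to show that a tame class $\beta\in\Brp(F_x)$ has index dividing $p$. If the valuation is not discrete, its residue field is $\kappa$, and $\beta=0$. If it is discrete, its residue field has trivial Brauer group, by the theorems of Tsen and Lang. Witt's description of the tame classes then gives $\beta=(\chi,\pi)$, with $\pi$ a parameter and $\chi$ an unramified character of order dividing $p$.
\end{proof}

Our last statement contains Theorem 1.

\begin{cor}
Over the function field of a curve over a $p$-adic field, every central division algebra of squarefree degree is cyclic.
\end{cor}

\begin{proof}
Such an algebra is a tensor product of division algebras of distinct prime degrees $\ell$. The factors with $\ell\neq p$ are cyclic by ([S2], 5.1), and the factor with $\ell=p$ is cyclic by (\ref{degreep}). The tensor product of their cyclic maximal subfields is a cyclic maximal subfield.
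\end{proof}

\section*{References}

\begin{enumerate}

\item[{[A]}] A. A. Albert, \textit{Structure of Algebras}, Amer. Math. Soc. Colloq. Publ. {\bf 24}, 1939.

\item[{[ABGV]}] A. Auel, E. Brussel, S. Garibaldi and U. Vishne, \textit{Open problems on central simple algebras}, Transform. Groups {\bf 16} (2011), 219--264.

\item[{[B1]}] V. G. Berkovich, \textit{Spectral Theory and Analytic Geometry over Non-Archimedean Fields}, Math. Surveys Monogr. {\bf 33}, Amer. Math. Soc., 1990.

\item[{[B2]}] V. G. Berkovich, \textit{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES {\bf 78} (1993), 5--161.

\item[{[BK]}] S. Bloch and K. Kato, \textit{$p$-adic \'etale cohomology}, Publ. Math. IH\'ES {\bf 63} (1986), 107--152.

\item[{[Br]}] E. Brussel, \textit{Division algebra cyclicity in prime degree over a $p$-adic curve}, arXiv:1402.0896.

\item[{[BMT]}] E. Brussel, K. McKinnie and E. Tengan, \textit{Cyclic length in the tame Brauer group of the function field of a $p$-adic curve}, arXiv:1307.3345.

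\item[{[CTPS]}] J.-L. Colliot-Th\'el\`ene, R. Parimala and V. Suresh, \textit{Patching and local-global principles for homogeneous spaces over function fields of $p$-adic curves}, Comment. Math. Helv. {\bf 87} (2012), 1011--1033.

\item[{[HHK]}] D. Harbater, J. Hartmann and D. Krashen, \textit{Applications of patching to quadratic forms and central simple algebras}, Invent. Math. {\bf 178} (2009), 231--263.

\item[{[JW]}] B. Jacob and A. Wadsworth, \textit{Division algebras over Henselian fields}, J. Algebra {\bf 128} (1990), 126--179.

\item[{[K1]}] K. Kato, \textit{Galois cohomology of complete discrete valuation fields}, Lecture Notes in Math. {\bf 967}, Springer, 1982, 215--238.

\item[{[K2]}] K. Kato, \textit{Class field theory, $\mathscr D$-modules, and ramification on higher dimensional schemes, Part I}, Amer. J. Math. {\bf 116} (1994), 757--784.

\item[{[Li]}] J. Lipman, \textit{Desingularization of two-dimensional schemes}, Ann. of Math. {\bf 107} (1978), 151--207.

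\item[{[Me]}] V. Mehmeti, \textit{Patching over Berkovich curves and quadratic forms}, Compos. Math. {\bf 155} (2019), 2399--2438.

\item[{[MS]}] A. S. Merkurjev and A. A. Suslin, \textit{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 46} (1982), 1011--1046.

\item[{[PS]}] R. Parimala and V. Suresh, \textit{Period-index and $u$-invariant questions for function fields over complete discretely valued fields}, Invent. Math. {\bf 197} (2014), 215--235.

\item[{[R]}] M. Rost, \textit{The chain lemma for Kummer elements of degree $3$}, C. R. Acad. Sci. Paris S\'er. I Math. {\bf 328} (1999), 185--190.

\item[{[S1]}] D. J. Saltman, \textit{Division algebras over discrete valued fields}, Comm. Algebra {\bf 8} (1980), 1749--1774.

\item[{[S2]}] D. J. Saltman, \textit{Cyclic algebras over $p$-adic curves}, J. Algebra {\bf 314} (2007), 817--843.

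\item[{[Z]}] Y. Zhao, \textit{Brauer $p$-dimension and Kato's Swan conductor}, arXiv:2410.02926.

\end{enumerate}

\end{document}
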